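\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{nexpl}[theorem]{Non-example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\Norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title[Desingularization of hyperbolic orbifolds]{The Eguchi--Hanson metric and desingularization of closed hyperbolic orbifolds}
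\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $O$ be a closed hyperbolic $4$-orbifold with singular points of type $\R^4/\pm1$. The curvature obstruction to attaching Eguchi--Hanson metrics never vanishes on $O$, and Ozuch proved that $O$ is not a limit of smooth Einstein manifolds. We show that a resolution of $O$ nevertheless carries an Einstein metric if every singular point is close to another one. How close depends only on the number of singular points. The two bubbles of a pair have opposite orientations, and the curvature created by each cancels the obstruction at the other. We construct such orbifolds, and we prove that the closeness condition is necessary. This produces closed Einstein $4$-manifolds with holonomy $\mathrm{SO}(4)$ at arbitrarily small Gromov--Hausdorff distance from singular hyperbolic orbifolds.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
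\tableofcontents

\section{Introduction}\label{intro}

Let $I$ be an orthogonal complex structure on $\R^4$. The minimal resolution of $(\R^4,I)/\pm1$ is diffeomorphic to $T^*S^2$, and for each scale $\ep>0$ it carries a Ricci-flat K\"ahler asymptotically locally Euclidean (ALE) metric, the Eguchi--Hanson metric \eqref{EH}. We call this metric positive or negative according to the orientation defined by $I$.

In this paper, a \emph{hyperbolic orbifold} is a closed, connected, oriented orbifold $(O,g_0)=\HH^4/\Gamma$ of curvature $-1$ whose singular set is nonempty and consists of points of type $\R^4/\pm1$. Replacing a small ball around each singular point by an Eguchi--Hanson metric gives a smooth manifold, which we call a resolution of $O$. We wish to know when this can be done so that the result is Einstein.

\begin{deff}\label{desing}
A sequence $O_k$ of hyperbolic orbifolds is \emph{desingularizable} if, for large $k$, there are closed oriented $4$-manifolds $(M_k,g_k)$ with $\Ric(g_k)=-3g_k$ and maps $\phi_k:O_k\to M_k$ such that:
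\begin{enumerate}
\item $\phi_k$ is a Gromov--Hausdorff approximation with error tending to $0$;
\item for any singular points $p_k\in O_k$ there are $\ep_k\to0$ such that $(M_k,\ep_k^{-2}g_k,\phi_k(p_k))$ converges smoothly to the Eguchi--Hanson metric.
\end{enumerate}
\end{deff}

The answer involves a single number. With $p,p'$ ranging over the singular points, let
\begin{align}
\gap(O)=\max_{p}\ \min_{p'\neq p}\ \dist(p,p'),
\end{align}
and let $\gap(O)=\infty$ if there is only one singular point. Our main result is the following.

\begin{theorem}\label{main}
Let $O_k$ be hyperbolic orbifolds with a bounded number of singular points. If $\gap(O_k)\to0$, then the sequence $O_k$ is desingularizable.

More precisely, for large $k$ the singular points fall into pairs, and $M_k$ is a resolution of $O_k$ with one positive and one negative Eguchi--Hanson metric at each pair. At a pair of points a distance $d$ apart, both scales satisfy
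\begin{align}\label{scale}
\ep^4=\Big(\frac{60}{\pi^6}+o(1)\Big)d^6 .
\end{align}
The Einstein metric $g_k$ has holonomy $\mathrm{SO}(4)$.
\end{theorem}

No symmetry is assumed, nor any bound on the volume or the systole, and different pairs may collide at unrelated rates. The hypotheses can be met:

\begin{theorem}\label{examples}
There is a sequence of hyperbolic orbifolds with a bounded number of singular points and $\gap(O_k)\to0$.
\end{theorem}

We also prove a non-existence result, which needs no bound on the number of singular points.

\begin{theorem}\label{converse}
If a sequence $O_k$ of hyperbolic orbifolds is desingularizable, then $\gap(O_k)\to0$.
\end{theorem}

\begin{nexpl}
Let the $O_k$ be singular finite covers of one hyperbolic orbifold. Then $\gap(O_k)$ is bounded below, so the sequence is not desingularizable.
\end{nexpl}

\subsection{Relation to earlier work}
Anderson \cite[\S7.I]{Anderson} records as a long-standing problem whether Einstein orbifolds can be resolved to smooth Einstein manifolds which are close to them in the Gromov--Hausdorff sense. For closed $4$-orbifolds, the positive results come from K\"ahler geometry; see for example \cite{LeBrunSinger,Spotti,BiquardRollin}. Theorems \ref{main} and \ref{examples} give a positive answer with generic holonomy. We know of no earlier closed Einstein $4$-manifold with holonomy $\mathrm{SO}(4)$ obtained by attaching ALE spaces to orbifold points. The negative Einstein manifolds of \cite{AndersonDehn,Bamler,FP} are aspherical, whereas $M_k$ contains spheres of self-intersection $2$ and $-2$. The recent work \cite{LiSun,OzuchToric} on positive Einstein metrics relies on torus actions.

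Outside of K\"ahler geometry, the known results for closed orbifolds point the other way. Biquard \cite{Biquard} found that an Eguchi--Hanson metric can be attached at $p$ only if its K\"ahler form lies in the kernel of the curvature operator at $p$. Morteza and Viaclovsky \cite{MV} found the corresponding obstruction for the Calabi metric in higher dimensions. Ozuch \cite{Ozuch,OzuchInt} extended Biquard's obstruction to Gromov--Hausdorff limits, and proved that no hyperbolic orbifold in our sense is a limit of smooth Einstein manifolds. Further restrictions appear in \cite{OzuchHigher,LeBrunOzuch,Yao}. Thus each $O_k$ lies at a positive distance from the smooth Einstein manifolds, and we show that this distance has no uniform lower bound.

Page \cite{Page} proposed obtaining non-K\"ahler Einstein metrics from Eguchi--Hanson metrics of both orientations. On $T^4/\pm1$, Brendle and Kapouleas \cite{BK} found that the interaction between opposite bubbles obstructs the most symmetric configuration, and Ozuch \cite{OzuchHigher} interpreted this interaction as a curvature. Theorem \ref{main} carries out Page's proposal on a hyperbolic background. It does not decide his question for $T^4/\pm1$, nor whether a fixed closed orbifold of generic holonomy can be a limit of smooth Einstein $4$-manifolds.

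\subsection{Method}
We follow the scheme of \cite{Biquard,MV}. One solves the Einstein equation modulo the decaying deformations of the bubble, and computes the obstruction by pairing these with the quadratic term of the surrounding metric. One then cancels the obstruction by a global solution of the linearized equation which changes that quadratic term. In \cite{Biquard,MV} this solution comes from varying the conformal infinity. A closed hyperbolic orbifold has no smooth solution of this kind. However, each bubble supplies a solution with a pole, whose curvature at distance $d$ has size $\ep^4d^{-6}$. This competes with the hyperbolic curvature when $\ep$ is comparable to $d^{3/2}$, which is much smaller than $d$. The scale is therefore an unknown to be solved for, and only the first obstruction has to be computed.

The paper is organized as follows. Section \ref{EHsec} contains the computations on the Eguchi--Hanson metric and solves the balancing condition. In Section \ref{hypsec} we prove a uniform estimate for the linearized operator on hyperbolic orbifolds. The approximate metric is defined in Section \ref{approxsec}, the Lyapunov--Schmidt reduction is carried out in Section \ref{LSsec}, and the obstruction is computed in Section \ref{obssec}. Theorem \ref{examples} is proved in Section \ref{exsec}, and Theorems \ref{main} and \ref{converse} in Section \ref{endsec}.

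\section{Infinitesimal deformations of the Eguchi--Hanson metric}\label{EHsec}

As in \cite{MV}, we write $(\delta h)_b=-\nabla^ah_{ab}$ and $(\delta^*\alpha)_{ab}=\frac12(\nabla_a\alpha_b+\nabla_b\alpha_a)$, and set
\begin{align*}
B=\delta+\tfrac12d\tr,\qquad P=\tfrac12\nabla^*\nabla-\mathring R,\qquad (\mathring Rh)_{ab}=R_{acbd}h^{cd}.
\end{align*}
Then $B\delta^*=\frac12(\nabla^*\nabla-\Ric)$. Let $e$ be the Euclidean metric on $\R^4$, let $r=|x|$, and let $a\odot b=\frac12(a\otimes b+b\otimes a)$. The linearized Ricci tensor at $e$ is $\Ric'(u)=-\frac12\Delta u-\delta^*Bu$.

We view $2$-forms on $\R^4$ as skew matrices, with $\inn{\zeta,\xi}=-\frac14\tr(\zeta\xi)$. The unit vectors of $\Lambda^\pm$ are the orthogonal complex structures. If $\zeta,\xi$ lie in the same space $\Lambda^\pm$, then $\zeta\xi+\xi\zeta=-2\inn{\zeta,\xi}$. If they lie in opposite spaces, they commute. The form $\frac18R_{abcd}\zeta^{ab}\xi^{cd}$ equals $K\inn{\zeta,\xi}$ in constant curvature $K$, and its linearization at $e$ in the direction $u$ is
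\begin{align}\label{lincurv}
\cR_u(\zeta,\xi)=-\frac14\sum_{a,b}(\zeta\p)_a(\xi\p)_b\,u_{ab},\qquad (\zeta\p)_a=\sum_c\zeta_{ac}\p_c .
\end{align}

\subsection{The Eguchi--Hanson metric}
For $0\ne\zeta\in\Lambda^\pm$, let $\Pi$ be the orthogonal projection onto the span of $x$ and $\zeta x$. The Eguchi--Hanson metric with complex structure $I=\zeta/|\zeta|$ and scale $\ep=|\zeta|^{1/2}$ is
\begin{align}\label{EH}
g_\zeta=(1+\ep^4r^{-4})^{-1/2}\,\Pi+(1+\ep^4r^{-4})^{1/2}(e-\Pi).
\end{align}
It has the expansion $g_\zeta=e+H_\zeta+O(\ep^8r^{-8})$, where
\begin{align}\label{Hdef}
(H_\zeta)_{ab}=\frac{\ep^4}{2r^4}(e-2\Pi)_{ab}=-\frac18\big(|\zeta|^2\p_a\p_b+(\zeta\p)_a(\zeta\p)_b\big)r^{-2}.
\end{align}
The tensor $H_\zeta$ is harmonic, traceless and divergence-free.

For $\xi$ in the same space $\Lambda^\pm$ as $I$, put
\begin{align}
Q_\xi(x)=\tfrac12\inn{I,\xi}|x|^2e+x\odot\xi Ix-Ix\odot\xi x .
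\end{align}
This tensor is traceless, and its components are harmonic quadratic polynomials.

\begin{lem}\label{kernel}
On $g_I$, the solutions of $Ph=0$ with $h=O(r^{-1/4})$ form a three-dimensional space $\{o_\xi\}$. Here $o_\xi$ is traceless, depends linearly on $\xi$, and satisfies
\begin{align*}
o_\xi=r^{-6}Q_\xi+O(r^{-8}),\qquad \inn{o_\xi,o_{\xi'}}=(1+r^4)^{-2}\inn{\xi,\xi'} .
\end{align*}
The expansion may be differentiated.
\end{lem}
\begin{proof}
For $L^2$ solutions this is in \cite[\S1]{Biquard}. The explicit formulas are also given in \cite[\S2]{BK}, whose $o_1,o_2,o_3$ are our $2o_\xi$ for an orthonormal basis of $\xi$'s. If $h$ merely decays, then $\tr h$ and $Bh$ decay and are annihilated by $\nabla^*\nabla$, so they vanish. The standard expansion at infinity reads $h=cr^{-2}+O(r^{-5/2})$ with $c$ a constant tensor, and $\delta h=0$ forces $c=0$. Hence $h\in L^2$.
\end{proof}

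\subsection{The obstruction as a curvature}
The next lemma is the four-dimensional form of the computation in \cite[\S3]{MV}, and goes back to \cite{Biquard}.

\begin{lem}\label{flux}
Let $u$ be a smooth symmetric $2$-tensor on $\{r\le r_0\}\subset\R^4$ such that $Bu=0$ and $\Delta u$ is a multiple of $e$. Then
\begin{align}
\int_{r=r_0}\Big(\inn{u,\p_r(r^{-6}Q_\xi)}-\inn{\p_ru,r^{-6}Q_\xi}\Big)=-2\pi^2\,\cR_u(I,\xi)(0).
\end{align}
\end{lem}
\begin{proof}
Since $r^{-6}Q_\xi$ is harmonic and traceless, the integral does not depend on the radius, which we let tend to $0$. The constant and linear Taylor terms of $u$ are orthogonal to $Q_\xi$ on spheres. The quadratic term $u_2$ contributes
\begin{align*}
-6\int_{S^3}\inn{u_2,Q_\xi}=-\frac{\pi^2}{2}\sum_{a,b}Q_\xi(\p)_{ab}\,u_{ab}(0),
\end{align*}
because $\int_{S^3}x_ax_bx_cx_d=\frac{\pi^2}{12}(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})$. Now $Bu=0$ means $\sum_a\p_au_{ab}=\frac12\p_b\tr u$, and $\sum_b(\xi I\p)_b\p_b=-\inn{I,\xi}\Delta$. So the contributions of the first two terms of $Q_\xi$ cancel. By \eqref{lincurv}, the third term contributes $4\cR_u(I,\xi)$ to the sum.
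\end{proof}

We also need the curvature created by a bubble; compare \cite[\S4]{BK} and \cite{OzuchHigher}.

\begin{lem}\label{tidal}
If $\zeta$ and $\xi$ have the same orientation, then $\cR_{H_\zeta}(\xi,\xi)=0$. If they have opposite orientations, then
\begin{align}
\cR_{H_\zeta}(\xi,\xi)=4r^{-10}\big(3\inn{\xi x,\zeta x}^2-|\xi|^2|\zeta|^2r^4\big).
\end{align}
\end{lem}
\begin{proof}
Let $q(x)=\inn{\xi x,\zeta x}$. By \eqref{lincurv} and \eqref{Hdef}, $\cR_{H_\zeta}(\xi,\xi)=\frac1{32}q(\p)^2r^{-2}$. In the first case $q$ is a multiple of $r^2$. In the second, $q$ is harmonic and $|\nabla q|^2=4|\xi|^2|\zeta|^2r^2$, so $Y=q^2-\frac13|\xi|^2|\zeta|^2r^4$ is a harmonic quartic. Hence $q(\p)^2r^{-2}=Y(\p)r^{-2}=384\,r^{-10}Y$.
\end{proof}

\subsection{The balancing condition}
We identify both $\Lambda^+$ and $\Lambda^-$ isometrically with $\R^3=e_1^\perp$ by $\zeta\mapsto\zeta e_1$. For $z=(z^+,z^-)\in\R^3\times\R^3$, define $\Theta=(\Theta^+,\Theta^-)$ by
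\begin{align}\label{Theta}
\Theta^\pm(z)=-z^\pm+\tfrac12\big(3(z^+\cdot z^-)z^\mp-|z^\mp|^2z^\pm\big).
\end{align}
This will be the limit of the obstruction at a pair of singular points.

\begin{lem}\label{degree}
The sphere $\mathcal S=\{z^+=z^-,\ |z^+|=1\}$ has a compact tubular neighborhood $\mathcal U\subset\{z^+\ne0,\ z^-\neq0\}$ such that $\Theta^{-1}(0)\cap\mathcal U=\mathcal S$ and $\deg(\Theta,\mathcal U,0)=-2$.
\end{lem}
\begin{proof}
The map $\Theta$ vanishes on $\mathcal S$ and is the gradient of
\begin{align*}
F=-\tfrac12\big(|z^+|^2+|z^-|^2\big)+\tfrac14\big(3(z^+\cdot z^-)^2-|z^+|^2|z^-|^2\big).
\end{align*}
Write $z^\pm=(1+a^\pm)n+b^\pm$ with $|n|=1$ and $b^\pm\perp n$. The quadratic part of $F$ at $(n,n)$ is $2a^+a^--\frac34|b^+-b^-|^2$. Thus $\mathcal S$ is a nondegenerate critical manifold of index $3$. Adding a small multiple of a height function on $\mathcal S$ leaves two nondegenerate critical points near $\mathcal S$, of indices $3$ and $5$.
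\end{proof}

\section{Analysis on hyperbolic orbifolds}\label{hypsec}

\subsection{The thin part}
Let $O=\HH^4/\Gamma$ be a hyperbolic orbifold. Every nontrivial element of $\Gamma$ with a fixed point is a point reflection, so the stabilizer of a geodesic acts faithfully on it. By the Margulis lemma, there is a universal $\mu\in(0,\frac12)$ such that the elements moving a given point by at most $\mu$ generate a group which is finite or preserves a geodesic.

In Fermi coordinates $x=(s,y)\in\R\times\R^3$ about a geodesic, with $\rho=|y|$,
\begin{align}\label{fermi}
g_0=\cosh^2\!\rho\,ds^2+d\rho^2+\sinh^2\!\rho\,g_{S^2}=e+u_0+O(\rho^4),
\end{align}
where the components of $u_0$ are quadratic forms in $y$. We have $\cR_{u_0}(\zeta,\xi)=-\inn{\zeta,\xi}$ and $\Ric'(u_0)=-3e$.

\begin{lem}\label{tube}
There are universal constants $d_*,C>0$ with the following property. Let $\gamma$ be a geodesic through the centers of two distinct point reflections in $\Gamma$ at distance $d'\le d_*$. In suitable Fermi coordinates, the stabilizer of $\gamma$ is generated by
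\begin{align}
x\mapsto-x,\qquad x\mapsto2de_1-x,
\end{align}
where $0<d\le d'$. Any other such geodesic $\gamma'$ satisfies
\begin{align}\label{far}
\dist(\gamma,\gamma')\ge\log(1/d)-C>10 .
\end{align}
Hence the quotient of $\{\rho<3\}$ by the stabilizer embeds in $O$ and contains exactly two singular points, at distance $d$ from each other.
\end{lem}
\begin{proof}
The stabilizer acts discretely and faithfully on $\gamma$ and contains two reflections. So it is infinite dihedral and has the stated form. It contains $\tau(x)=x+2de_1$, whose displacement $D$ satisfies $\sinh(D/2)=\cosh\rho\,\sinh d$. The corresponding translation $\tau'$ moves the points of $\gamma'$ by at most $2d_*\le\mu$. Since $\tau$ and $\tau'$ preserve no common geodesic, $D>\mu$ on $\gamma'$. This gives \eqref{far}.
\end{proof}

The orbifold may have other thin regions, which we control as follows. For $x\in O$ with a lift $\tilde x$, let
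\begin{align}
m(x)=\#\{\sigma\in\Gamma:\dist(\tilde x,\sigma\tilde x)\le2\}.
\end{align}
This bounds the multiplicity of the projection $B(\tilde x,1)\to O$.

\begin{lem}\label{mult}
There is a universal $C$ with $m(x)\le Ce^{2\dist(x,x')}m(x')$ for all $x,x'\in O$.
\end{lem}
\begin{proof}
Cover $B(\tilde x,2)$ by a bounded number of balls of radius $\mu/2$. This shows that $m(x)$ is at most $C$ times the number of elements moving $\tilde x$ by at most $\mu$. If these generate a finite group, it has order at most $2$ and we are done. Otherwise they generate a group containing a cyclic group $Z$ of screw motions with index at most $2$. It suffices to count the elements of $Z$ moving $\tilde x$ by at most $1$.

The group $Z$ lies in a group $\R\times S^1$ of translations along its axis and rotations about a plane containing the axis. The displacement $D$ of $(t,\vartheta)$, $|\vartheta|\le\pi$, is given by
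\begin{align*}
\sinh^2(D/2)=a^2\sinh^2(t/2)+b^2\sin^2(\vartheta/2),
\end{align*}
where $a$ is $\cosh$ of the distance to the axis and $b$ is $\sinh$ of the distance to the plane. So the elements to be counted lie in a box $|t|\le C/a(\tilde x)$, $|\vartheta|\le C/(1+b(\tilde x))$. Choose a lift $\tilde x'$ at distance $L=\dist(x,x')$ from $\tilde x$. From $\tilde x$ to $\tilde x'$, the functions $a$ and $1+b$ grow by a factor of at most $2e^L$. We can therefore divide the box into $Ce^{2L}$ smaller boxes, so that the quotient of two elements of one small box moves $\tilde x'$ by at most $2$. Each small box contains at most $m(x')$ elements of $Z$.
\end{proof}

\subsection{Function spaces}
From here to the end of Section \ref{obssec}, $O=O_k$ is as in Theorem \ref{main}, $k$ is large, and we omit it from the notation. By Lemma \ref{tube}, the singular points lie in disjoint tubes $T_j=\{\rho<3\}$, $1\le j\le N$, with cores $\gamma_j$. In $T_j$ they are $p_j^+=0$ and $p_j^-=d_je_1$, and $d_j\to0$. After splitting the sequence into finitely many subsequences, we may assume $N$ is constant. Constants $C$ are independent of $k$ and of the gluing parameters introduced below, and $o(1)$ means convergence to zero as $k\to\infty$, uniformly in these parameters. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

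Extend $\rho$ to $O$ as the distance to $\bigcup\gamma_j$. Put $O'=\{\rho\ge1\}$ and
\begin{align}
\Omega=\sum_j\big(d_je^{-\dist(\cdot,\gamma_j)}\big)^{5/4}.
\end{align}
We define a length scale $w$ and a weight $W$ by
\begin{align}\label{weights}
(w,W)=\begin{cases}
\big(\max(\rho,d_j),\ d_j^{3/4}w^{5/4}\big)&\text{on }T_j\setminus O',\\
\big(1,\ m^{1/2}\Omega\big)&\text{on }O'.
\end{cases}
\end{align}
On $T_j$, Lemma \ref{tube} shows that $m$ is comparable to $d_j^{-1}$ and $\Omega$ to $d_j^{5/4}$. So the two formulas are comparable near $\rho=1$. Lemma \ref{mult} gives
\begin{align}\label{Wsmall}
W\le C\sum_jd_j^{3/4}e^{-\dist(\cdot,\gamma_j)/4}.
\end{align}

Let $|h|_{l,x}$ be the $C^{l,1/2}$ norm of the lift of $h$ to $B(\tilde x,w(x)/100)$, in which a derivative or H\"older quotient of order $i$ is multiplied by $w(x)^i$. For $l=0,2$ set
\begin{align}\label{norm}
\Norm h_l=\sup_x\frac{w^{2-l}|h|_{l,x}}{W}+\Big(\int_{O'}\frac{|h|_{l,x}^2}{\Omega^2}\Big)^{1/2}.
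\end{align}
Norms combining an integral and a supremum are used for the Einstein equation in \cite{FP,HJ}. Playing an exponential weight against the multiplicity in a Margulis tube is an idea from \cite{HJ,Jackel}.

\subsection{The linear estimate}
Let $P_0$ and $B_0$ be the operators of $g_0$. We regard a symmetric matrix as a tensor on $T_j$ with constant components in Fermi coordinates.

\begin{prop}\label{outer}
Let $u$ be a $C^{2,1/2}$ symmetric $2$-tensor on $O$, and let $u_j$ be its matrix at $p_j^+$. Then
\begin{align}
\sum_jd_j^{-3/4}|u_j|+\Big\Vert u-\sum_j\chi(\rho)u_j\Big\Vert_2\le C\Norm{P_0u}_0 .
\end{align}
\end{prop}
\begin{proof}
Let $f=P_0u$ and assume $\Norm f_0\le1$. On $T_j$ we have $|f|\le Cd_j^{3/4}\rho^{-3/4}$, so $\int_{T_j}|f|^2\le Cd_j^{5/2}$. Hence $\int_O\Omega^{-2}|f|^2\le C$.

We have $P_0v=\frac12\nabla^*\nabla v-v+(\tr v)g_0$. For traceless $v$, Koiso's Bochner formula \cite{Koiso} reads
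\begin{align*}
\int_O\big(|\nabla v|^2-4|v|^2\big)=\int_O\Big(\tfrac12\sum_{a,b,c}|\nabla_av_{bc}-\nabla_bv_{ac}|^2+|\delta v|^2\Big)\ge0 .
\end{align*}
Treating the trace separately, we get $\int\inn{P_0v,v}\ge\int|v|^2$ for all $v\in H^1$. We apply this to $v=u/\Omega$. Since $|\nabla\log\Omega|\le\frac54$,
\begin{align*}
\int_O\inn{f/\Omega,v}=\int_O\inn{P_0v,v}-\frac12\int_O|\nabla\log\Omega|^2|v|^2\ge\frac7{32}\int_O|v|^2 .
\end{align*}
Therefore
\begin{align}\label{L2}
\int_O\Omega^{-2}|u|^2\le C .
\end{align}

If $\rho(x)\ge\frac14$, interior estimates in $\HH^4$ give
\begin{align}\label{interior}
|u|_{2,x}^2\le C\int_{B(\tilde x,1/8)}\big(|u|^2+|f|_{0,x'}^2\big)\,dx' .
\end{align}
The integrand divided by $\Omega^2$ has bounded integral over $\{\rho\ge\frac18\}$. So the right side of \eqref{interior} is at most $Cm(x)\Omega(x)^2$. Dividing \eqref{interior} by $\Omega(x)^2$ and using Fubini's theorem also gives $\int_{O'}\Omega^{-2}|u|_{2,x}^2\le C$.

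It remains to treat $\{\rho\le\frac14\}\subset T_j$. Lift to the unit ball about $0$ in Fermi coordinates. There $\Norm u_{L^2}\le Cd_j^{3/4}$ by \eqref{L2}, and on any ball of radius $t$ we have $\int|f|^2\le Cd_j^{3/2}t^{5/2}$. By the interior estimate for elliptic systems in Morrey spaces, $\nabla^2u$ satisfies the same bound on balls in $\{|x|\le\frac34\}$. By Morrey's Dirichlet growth theorem, the $C^{1,1/4}$ norm of $u$ on $\{|x|\le\frac12\}$ is then at most $Cd_j^{3/4}$. See \cite[Chapter III]{Giaquinta} for both results.

In particular $|u_j|\le Cd_j^{3/4}$. The components of $u$ are even functions, so their gradients vanish at $0$, and $|u-u_j|\le Cd_j^{3/4}|x|^{5/4}$. Every point of $T_j$ has a lift with $|s|\le d_j$, so $|u-u_j|\le CW$. Finally $P_0u_j=O(d_j^{3/4})$ with all derivatives, and $d_j^{3/4}\le CW/w^2$. Schauder estimates at scale $w$ complete the proof.
\end{proof}

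\section{The approximate metric}\label{approxsec}

For each $j$, the gluing parameters are a point $z_j\in\mathcal U$ and a symmetric $4\times4$ matrix $a_j$ with $|a_j|\le1$. Put
\begin{align}\label{param}
A_j=d_j^{1/2}a_j,\qquad \zeta_j^\pm=\kappa\,d_j^3z_j^\pm\in\Lambda^\pm,\qquad \kappa=\sqrt{60}\,\pi^{-3}.
\end{align}
The role of $A_j$ is to absorb the constant term in Proposition \ref{outer}, which may be much larger than $d_j^2$. Constant tensors are split off in a similar way in \cite{Ozuch}. When working in one tube we drop the index $j$.

On $T_j$ let $g_A=g_0+\chi(\rho)A$. Near $p=p_j^\pm$ we use the coordinates $x'=(1+A)^{1/2}(x-p)$, in which $e+A$ is the standard Euclidean metric. We write $r=|x'|$, $\zeta=\zeta_j^\pm$ and $\ep=|\zeta|^{1/2}$. Note that $\ep$ is comparable to $d^{3/2}$. Define the resolution $M$ and the approximate metric $g_b$ by
\begin{align}
g_b=\begin{cases}
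\chi(8r/d)\,g_\zeta+(1-\chi(8r/d))\,g_A&\text{for }r\le d/4,\\
g_A&\text{on the rest of }T_j,\\
g_0&\text{outside the tubes.}
\end{cases}
\end{align}
For fixed $k$, the manifolds $(M,g_b)$ form a smooth family over the parameter space. Local trivializations are obtained by cutting off linear maps of the coordinates $x'$.

On $M$ we use the norms \eqref{norm}, with one change. For $r\le d/3$ we set
\begin{align}
w=\max(r,\ep),\qquad W=d^{9/4}w^{-1/4},
\end{align}
and compute $|h|_{l,x}$ on $(M,g_b)$ itself. On this region $W\le Cd^{15/8}$. Together with \eqref{Wsmall}, this gives $\sup_MW=o(1)$. On all the balls used to define the norms, $w^{-2}g_b$ has uniformly bounded geometry.

Let $\theta=1-\chi(\rho/d_j)$ on $T_j$, and $\theta=1$ elsewhere. For a symmetric matrix $q$, define a tensor $E_j(q)$ supported in $T_j$, and a $1$-form $\beta$, by
\begin{align}
E_j(q)=\theta\,P_0(\chi(\rho)q),\qquad \beta=\sum_j\theta\,B_0(\chi(\rho)A_j).
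\end{align}
Writing $P_b,B_b$ for the operators of $g_b$, the gauged Einstein operator is
\begin{align}
\Phi(h)=\Ric(g)+3g+\delta_g^*(\beta+B_bh),\qquad g=g_b+h .
\end{align}

\begin{lem}\label{error}
We have
\begin{align}
\Phi(h)=\sum_jE_j(A_j)+f_0+P_bh+\cN(h),
\end{align}
where $\Norm{f_0}_0\le C$ and $\cN(0)=0$. On any ball of fixed radius for $\Norm\cdot_2$,
\begin{align}\label{lip}
\Norm{\cN(h)-\cN(h')}_0\le o(1)\Norm{h-h'}_2 .
\end{align}
For $h$ in such a ball and $r\le d/10$, we have $f_0=3g_\zeta$ and
\begin{align}\label{quad}
|\cN(h)|\le C\big(W+w^{-2}W^2\big).
\end{align}
\end{lem}
\begin{proof}
Set $f_0=\Phi(0)-\sum E_j(A_j)$, which vanishes outside the tubes. The linearization of $\Ric+3g$ at $g_0$ is $P_0-\delta^*B_0$. So for $\rho\ge2d$ we have $f_0=O(|A|^2)=O(d)$ with all derivatives, and this contributes $O(d^{1/4})$ to the norm.

For $\rho\le2d$ we have $W/w^2\ge C^{-1}$, so it suffices to see that $|f_0|_{0,x}\le C$. The metric $g_b$ is Ricci-flat for $r\le d/8$, and elsewhere in this region it equals $e+A+O(d^2)$ at scale $d$. The Christoffel symbols of \eqref{fermi} are $O(\rho)$, so $\beta=O(|A|\rho)$ and $\delta^*\beta=O(|A|)$. The bound follows.

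The linearization of $\Phi$ at $0$ differs from $P_b$ by terms of the form $(\Ric(g_b)+3g_b)*h$ and $\beta*\nabla h$. By the above, $w^2|\Ric(g_b)+3g_b|_{0,x}+w|\beta|_{0,x}=o(1)$. Bounded geometry then gives
\begin{align*}
w^2|\cN(h)-\cN(h')|_{0,x}\le C\big(o(1)+|h|_{2,x}+|h'|_{2,x}\big)|h-h'|_{2,x}.
\end{align*}
Since $|h|_{2,x}\le W\Norm h_2$, this implies \eqref{lip}. Where $g_b=g_\zeta$, the tensor $\cN(h)-3h$ is at least quadratic in $h$, which gives \eqref{quad}.
\end{proof}

\section{The Einstein equation modulo obstructions}\label{LSsec}

For a singular point $p=p_j^\pm$ and $\xi\in\Lambda^\pm$, let $o_{p,\xi}$ be the tensor with components $o_\xi(x'/\ep)$, where $I=\zeta/|\zeta|$. It lies in the kernel of the operator $P$ of $g_\zeta$. Put $\hat o_p(\xi)=\chi(r/\ep)o_{p,\xi}$.

Let $\mathcal X$ be the space of triples $(h,q,\lambda)$, where $q=(q_j)$ are symmetric matrices, $\lambda=(\lambda_p)$ with $\lambda_{p_j^\pm}\in\Lambda^\pm$, and $h$ is a $C^{2,1/2}$ symmetric $2$-tensor on $M$ such that
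\begin{align}\label{normal}
\int_M\inn{h,\hat o_p(\xi)}=0\quad\text{for all }p,\xi,\qquad
\int_{T_j\cap\{\rho=d_j\}}h_{ab}=0\quad\text{for all }j,a,b .
\end{align}
Here $h_{ab}$ are the components in Fermi coordinates. Writing $\ep_p,d_p$ for the values of $\ep,d$ at $p$, we give $\mathcal X$ the norm
\begin{align*}
\Norm h_2+\sum_jd_j^{-3/4}|q_j|+\sum_p(\ep_p/d_p)^{9/4}|\lambda_p| .
\end{align*}

\begin{prop}\label{linear}
For large $k$, the operator
\begin{align}
L(h,q,\lambda)=P_bh+\sum_jE_j(q_j)-\sum_p\hat o_p(\lambda_p)
\end{align}
is an isomorphism from $\mathcal X$ onto $(C^{0,1/2},\Norm\cdot_0)$, and $\Norm{L^{-1}}\le C$.
\end{prop}
\begin{proof}
The operator $P_b$ has index zero, and \eqref{normal} imposes as many conditions as there are unknowns $(q,\lambda)$. So it suffices to prove the a priori estimate. If it fails, then along a subsequence there are gluing parameters and elements $(h,q,\lambda)$ of norm $1$ with $\Norm{L(h,q,\lambda)}_0\to0$. We pass to further subsequences freely, and assume that the $z_j$ converge.

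\emph{Scale $\ep$.} In the coordinates $x'/\ep$, the components of $d^{-9/4}\ep^{1/4}h$ converge to those of a tensor $h_\infty=O(r^{-1/4})$ on $g_I$. It satisfies $Ph_\infty=\chi(r)o_{\xi}$, where $\xi=\lim(\ep/d)^{9/4}\lambda_p$. Pairing with $o_{\xi}=O(r^{-4})$ and integrating by parts gives $\xi=0$. Lemma \ref{kernel} and \eqref{normal} then give $h_\infty=0$.

\emph{Scale $d$.} Note that $E_j(q_j)=O(d^{3/4})$. So in the coordinates $x/d$, the components of $d^{-2}h$ converge to even harmonic functions on $\R^4\setminus\Z e_1$. They are $O(r^{-1/4})$ at the punctures, which are therefore removable, and $O(|x|^{5/4})$ at infinity. Hence they are constant, and they vanish by \eqref{normal}.

\emph{Intermediate scales.} Suppose $|h|/W$ is bounded below at points with $\ep\ll r\ll d$. Rescaling at these points gives a nonzero harmonic tensor on $\R^4\setminus\{0\}$ bounded by $Cr^{-1/4}$, which is impossible.

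Thus $|h|/W\to0$ uniformly on $\{\rho\le4d_j\}\subset T_j$, and the $\lambda$ part of the norm tends to $0$. By Schauder estimates, $|h|_{2,x}/W\to0$ uniformly on $\{\rho\le3d_j\}$.

\emph{The orbifold.} Consider $u=\theta h+\sum_j\chi(\rho)q_j$ as a tensor on $O$. Its matrix at $p_j^+$ is $q_j$, and
\begin{align*}
P_0u=\theta L(h,q,\lambda)+\theta(P_0-P_b)h+[P_0,\theta]h+(1-\theta^2)\sum_jP_0(\chi(\rho)q_j).
\end{align*}
Each term tends to $0$ in $\Norm\cdot_0$. For the second this holds because $A_j\to0$, and for the third by the previous paragraph. The fourth is $O(d_j^{3/4})$ and is supported where $W/w^2\ge C^{-1}$. By Proposition \ref{outer}, $d_j^{-3/4}|q_j|\to0$ and $\Norm{\theta h}_2\to0$. So the norm of $(h,q,\lambda)$ tends to $0$, a contradiction.
\end{proof}

\begin{prop}\label{LS}
For large $k$ there is $(h,q,\lambda)\in\mathcal X$ of norm at most $C$, depending continuously on the parameters $(z_j,a_j)$, such that
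\begin{align}\label{modulo}
\Phi(h)=\sum_jE_j(A_j-q_j)+\sum_p\hat o_p(\lambda_p).
\end{align}
\end{prop}
\begin{proof}
Equation \eqref{modulo} is equivalent to $(h,q,\lambda)=-L^{-1}(f_0+\cN(h))$. By Lemma \ref{error} and Proposition \ref{linear}, the right side is a contraction of any ball of sufficiently large fixed radius, once $k$ is large. The fixed point has norm at most $2\Norm{L^{-1}f_0}$. Continuity follows from the implicit function theorem in a local trivialization of the family $M$, together with uniqueness of the fixed point.
\end{proof}

\section{Computation of the obstruction}\label{obssec}

\begin{prop}\label{obstruction}
There is a universal constant $c>0$ such that the solution in Proposition \ref{LS} satisfies
\begin{align}
\lambda_{p_j^\pm}=-c\,|z_j^\pm|^{-1}\Theta^\pm(z_j)+o(1).
\end{align}
\end{prop}
\begin{proof}
It suffices to show that every sequence of parameters has a subsequence along which this holds. We may thus assume $z_j\to z$. We treat $p=p_j^+$; the other point is handled by exchanging the signs.

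\emph{The limit at scale $d$.} In the coordinates $x/d$, we may assume that the components of $d^{-2}h$ converge in $C^2_{loc}(\R^4\setminus\Z e_1)$ to an even tensor $h_\infty$ with period $2e_1$. It is $O(r^{-1/4})$ at the punctures and $O(\rho^{5/4})$ for large $\rho$, with the corresponding bounds on two derivatives.

For $n\in\Z$ let $H_n(x)=H_{\kappa z^\pm}(x-ne_1)$, with the sign $+$ for even $n$ and $-$ for odd $n$. The components of $d^{-2}(g_b-e-A)$ converge to a tensor $b$. It equals $H_n$ within distance $\frac18$ of $ne_1$, and equals $u_0$ at distance at least $\frac14$ from $\Z e_1$. Since $A_j,q_j\to0$, the limit of \eqref{modulo} is
\begin{align}\label{limiteq}
\Ric'(b+h_\infty)+3e+\delta^*Bh_\infty=0 .
\end{align}
Applying $B$ shows that $Bh_\infty$ is harmonic. It is $O(r^{-5/4})$ at the punctures, so it extends across them. It grows sublinearly and has odd components, so $Bh_\infty=0$.

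Near each puncture, \eqref{limiteq} reads $\Delta h_\infty=6e$, so $h_\infty$ extends smoothly. Hence
\begin{align*}
v=b+h_\infty-u_0-\sum_{n\in\Z}H_n
\end{align*}
extends to all of $\R^4$ and satisfies $\Ric'(v)=0$. The series converges absolutely. By the second Bianchi identity, the linearized curvature of $v$ is harmonic. It is periodic and $O(\rho^{-3/4})$, so it vanishes. Near the origin this says
\begin{align*}
\cR_{h_\infty}=\cR_{u_0}+\sum_{n\neq0}\cR_{H_n}.
\end{align*}
By Lemma \ref{tidal}, only odd $n$ contribute on $\Lambda^+$. Since $\sum_{n\text{ odd}}n^{-6}=\pi^6/480$ and $4\kappa^2\pi^6/480=\frac12$, we obtain for $\xi\in\Lambda^+$
\begin{align*}
\cR_{h_\infty}(\xi,\xi)(0)=-|\xi|^2+\tfrac12\big(3(\xi\cdot z^-)^2-|\xi|^2|z^-|^2\big).
\end{align*}
Polarizing and taking $I=z^+/|z^+|$ gives
\begin{align}\label{curvlimit}
\cR_{h_\infty}(I,\xi)(0)=|z^+|^{-1}\,\xi\cdot\Theta^+(z).
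\end{align}

\emph{Pairing with the kernel.} On the region $\{r\le d/10\}\subset M$ we have $g_b=g_\zeta$, and \eqref{modulo} reads
\begin{align*}
3g_\zeta+P_bh+\cN(h)=\hat o_p(\lambda_p).
\end{align*}
Integrate this against $\ep^{-4}o_{p,\xi}$, where $|\xi|=1$. This tensor is traceless and bounded by $Cw^{-4}$. The first term gives $0$. The right side gives $c_1\inn{\lambda_p,\xi}$, where $c_1=\int\chi(r)(1+r^4)^{-2}dV_{g_I}>0$. By \eqref{quad}, the contribution of $\cN(h)$ is at most
\begin{align*}
C\big(d^{9/4}\ep^{-1/4}+d^{9/2}\ep^{-5/2}\big)\le Cd^{3/4}.
\end{align*}
Since $P_bo_{p,\xi}=0$, Green's formula turns the remaining term into
\begin{align*}
\frac1{2\ep^4}\int_{r=d/10}\big(\inn{h,\nabla_\nu o_{p,\xi}}-\inn{\nabla_\nu h,o_{p,\xi}}\big).
\end{align*}
The boundary is a sphere modulo $\pm1$. By Lemmas \ref{kernel} and \ref{flux}, this expression converges to $-\frac{\pi^2}2\cR_{h_\infty}(I,\xi)(0)$. With \eqref{curvlimit}, the proposition follows for $c=\pi^2/(2c_1)$.
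\end{proof}

\section{Orbifolds with nearby singular points}\label{exsec}

In this section we prove Theorem \ref{examples}. The construction adapts Agol's construction of short geodesics \cite{Agol}, and uses the polyhedral hulls of Scott \cite{Scott} and of Agol, Long and Reid \cite{ALR}. The additional point is to obtain an orbifold in which \emph{all} singular points lie near a mirror.

Let $\Gamma_0$ be the reflection group of the regular right-angled $120$-cell in $\HH^4$. We call its mirrors \emph{walls}. Two distinct walls are disjoint or orthogonal. By \cite[\S3]{ALR}, $\Gamma_0$ is commensurable with the integral orthogonal group of
\begin{align*}
x_1^2+x_2^2+x_3^2+x_4^2-\tfrac12(1+\sqrt5)x_0^2
\end{align*}
over $K=\mathbb Q(\sqrt5)$. We use two standard consequences. First, as the number of variables is odd, $\Gamma_0$ consists of matrices over $K$. Second, the stabilizer in $\Gamma_0$ of a hyperplane defined over $K$ acts cocompactly on that hyperplane.

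\begin{proof}[Proof of Theorem \ref{examples}]
\emph{A hyperplane near a vertex.} Let $p$ be a vertex of the tessellation and $V$ one of the four walls through $p$. The other three meet in a geodesic $\gamma$ orthogonal to $V$. Let $\iota\in\Gamma_0$ be the product of the reflections in these three walls. It fixes $\gamma$ pointwise and acts on $V$ as the point reflection in $p$.

Since $\gamma$ is defined over $K$, for arbitrarily small $d\in(0,1)$ there is a hyperplane $S$, defined over $K$ and orthogonal to $\gamma$, at distance $d/2$ from $p$. The subgroup $\Gamma_S\subset\Gamma_0$ preserving $S$ and each of its sides acts cocompactly on $S$ and contains $\iota$.

\emph{A right-angled polyhedron.} Let $S_1$ be the closed $1$-neighborhood of $S$. Let $D_0$ be the intersection of all closed half-spaces which are bounded by walls and contain $S_1$ in their interior. It is a $\Gamma_S$-invariant union of cells.

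We claim that $D_0$ lies within a universal distance of $S$. Indeed, the open half-spaces beyond the facets of a cell cover the sphere at infinity by open discs. A convex set far from the center of the cell subtends a small visual angle there. So if $S_1$ is far enough from the center, it lies in one of these half-spaces, and the cell is not in $D_0$.

The facets of $D_0$ lie in walls at distance at least $1$ from $S$, so their diameters are universally bounded. The side of $V$ away from $S$ projects to a bounded subset of $S$. Hence the part of $D_0$ on that side is bounded, and $V_0=V\cap D_0$ is compact. The point $p$ is interior to $D_0$.

By residual finiteness, for any $R$ there is an orientation-preserving normal subgroup $G\subset\Gamma_S$ of finite index whose nontrivial elements move every point of $S$, and hence of $\HH^4$, by more than $R$. Take $R$ much larger than the diameters just mentioned. Let $D$ be obtained from $D_0$ by keeping the side of $S$ which contains $p$ and, for each $\sigma\in G$, the side of $\sigma V$ which contains $S$. Then $D$ is a right-angled convex polyhedron invariant under $G$ and $\iota$, and $D/G$ is a compact oriented manifold with corners. One facet of $D$ is the whole hyperplane $S$, and it meets no other facet. We call the facets other than $S$ and the $\sigma V_0$ \emph{outer}.

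\emph{One singular point.} Glue the facet $V_0$ of $D/G$ to itself by $\iota$, and call the result $X$. The point reflection of $\HH^4$ in $p$ preserves orientation, restricts to $\iota$ on $V$, and maps $D$ to its mirror image in $V$. The outer facets meeting $V_0$ are orthogonal to it, so they continue smoothly across it. Thus $X$ is a compact oriented orbifold of curvature $-1$ with right-angled corners. Its only singular point is $p$, which has type $\R^4/\pm1$.

The faces of $X$ other than $S/G$ are classes of outer facets. By the choice of $R$, such a class is either a single orbit $GU$, or $GU\cup G\iota U$ with $U$ meeting $V_0$. Also by the choice of $R$, two distinct facets in one class can meet only if they are a translate of such a pair $U,\iota U$. But these are disjoint. Indeed, a common point would project to a point $y\in V$ with both $y$ and $\iota y$ in the wall of $U$, and this wall would then contain their midpoint $p$. Hence no face of $X$ meets itself at a corner.

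\emph{Closing up.} Each face meets a universally bounded number of others, because outer facets have bounded diameter. So we can color the faces with a universal number $n_0$ of colors, giving different colors to faces which meet. In $X\times(\Z/2)^{n_0}$, identify $(x,v)$ with $(x,v+e_i)$ whenever $x$ lies in a face of color $i$. Orient the copies of $X$ according to the parity of $v$.

A component $O$ of the result is a hyperbolic orbifold with at most $2^{n_0}$ singular points. Each of them is within distance $d$ of another, its mirror image across a copy of $S/G$. Thus $\gap(O)\le d$, and $d$ was arbitrarily small.
\end{proof}

\section{Proofs of the main theorems}\label{endsec}

\begin{proof}[Proof of Theorem \ref{main}]
On the parameter space $(\mathcal U\times\{|a|\le1\})^N$, consider the continuous map
\begin{align*}
(z_j,a_j)_j\longmapsto\Big(-c^{-1}|z_j^+|\lambda_{p_j^+},\ -c^{-1}|z_j^-|\lambda_{p_j^-},\ d_j^{-1/2}(A_j-q_j)\Big)_j .
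\end{align*}
By Proposition \ref{obstruction} and the bound $|q_j|\le Cd_j^{3/4}$, it converges uniformly to $(\Theta(z_j),a_j)_j$. By Lemma \ref{degree}, the limit has no zero on the boundary and has degree $(-2)^N$. So for large $k$ there are parameters for which the right side of \eqref{modulo} vanishes. For these, the distance from $z_j$ to $\mathcal S$ tends to $0$, and \eqref{scale} follows from \eqref{param}.

The metric $g=g_b+h$ is smooth by elliptic regularity. With $\alpha=\beta+B_bh$, it satisfies $\Ric(g)+3g+\delta_g^*\alpha=0$. Applying $B_g$ gives $\nabla^*\nabla\alpha=\Ric(\alpha)$, and so
\begin{align*}
\tfrac12\Delta|\alpha|^2=|\nabla\alpha|^2+3|\alpha|^2+\tfrac12\inn{\alpha,d|\alpha|^2}.
\end{align*}
At a maximum of $|\alpha|^2$ this forces $\alpha=0$. Hence $\Ric(g)=-3g$.

Since $|h|_{2,x}\le CW=o(1)$, the rescaling $\ep^{-2}g$ at each exceptional sphere converges to the Eguchi--Hanson metric. The convergence is smooth because $g$ is Einstein. At a point outside the tubes, the curvature operator of $g$ is close to $-\mathrm{Id}$ and so is invertible. By the Ambrose--Singer theorem, the holonomy is $\mathrm{SO}(4)$.

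It remains to compare distances. The regions $\{\rho\le d_j\}\subset T_j$, their resolutions, and their boundaries are connected and have diameter $O(d_j)$. Let $\phi_k$ be the identity outside these regions, and let it map each region to its resolution, sending singular points to the corresponding exceptional spheres. Outside these regions, \eqref{Wsmall} and \eqref{param} give
\begin{align*}
|g-g_0|\le C\sum_jd_j^{1/2}e^{-\dist(\cdot,\gamma_j)/4}.
\end{align*}
The set $\{\dist(\cdot,\gamma_j)\le t\}$ has diameter at most $C(1+t)$ for both metrics. So along a minimizing geodesic of either metric, the integral of $e^{-\dist(\cdot,\gamma_j)/4}$ is at most $C$. Reroute such a geodesic along the boundaries of the small regions and measure its length in the other metric. This shows that $\phi_k$ changes distances by at most $C\sum_jd_j^{1/2}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
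Suppose not. After passing to a subsequence, there are singular points $p_k$ at a definite distance from all other singular points. By Lemma \ref{tube}, distinct lifts of $p_k$ are also a definite distance apart. So for some $r_1>0$, the ball $B(p_k,r_1)$ is isometric to the ball of that radius about the vertex of $\HH^4/\pm1$.

Let $x_k=\phi_k(p_k)$, let $\ep_k$ be as in Definition \ref{desing}, and put $w=\ep_k+\dist(\cdot,x_k)$. Orient $M_k$ so that the self-dual Weyl tensor $\cW^+$ of the Eguchi--Hanson limit vanishes. We first claim that
\begin{align}\label{scaleinv}
\sup_{B(x_k,r_1/2)}w^2|\cW^+|\to0 .
\end{align}
We use the following facts about noncollapsed limits of Einstein manifolds. Volumes converge, the convergence is smooth on the regular set, and a limit with constant volume ratio is a metric cone \cite{CC1,CC2}. The singular set has codimension at least four \cite{CN}.

At scales comparable to $1$ the limit is hyperbolic, and at scales comparable to $\ep_k$ it is the Eguchi--Hanson metric. So \eqref{scaleinv} holds at these scales. The Bishop--Gromov ratio at $x_k$ tends to $\frac12$ at radius $r_1/2$, and $\frac12$ is also the asymptotic volume ratio of the Eguchi--Hanson metric. By monotonicity, any rescaled limit at an intermediate scale is a cone. This cone is smooth away from the vertex and Ricci-flat of dimension four, hence flat. This proves \eqref{scaleinv}.

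Next we remove the weight. On an Einstein $4$-manifold with $\Ric=-3g$, the Weitzenb\"ock formula gives $\Delta|\cW^+|\ge-C(1+|\cW^+|)|\cW^+|$. Let $U=B(x_k,r_0)$ with $r_0\le\min(r_1/4,1/2)$. The Sobolev constant of $U$ is uniformly bounded, so its Dirichlet Green function is at most $C\dist^{-2}$. Therefore
\begin{align}\label{green}
|\cW^+|(x)\le\sup_{\p U}|\cW^+|+C\int_U\frac{(1+|\cW^+|)|\cW^+|}{\dist(x,\cdot)^2}.
\end{align}
The boundary term tends to $0$. By Bishop's inequality,
\begin{align*}
\int_U\dist(x,\cdot)^{-2}w^{-5/2}\le Cw(x)^{-1/2},\qquad \int_U\dist(x,\cdot)^{-2}w^{-1}\le C,
\end{align*}
with $C$ independent of $k$ and $r_0$. Let $b_k=\sup_Uw^{1/2}|\cW^+|$. The first bound, with \eqref{scaleinv} and \eqref{green}, gives $b_k\le o(1)+C(r_0^2+o(1))b_k$. We fix $r_0$ small and conclude that $b_k\to0$. The second bound and \eqref{green} then give $\sup_U|\cW^+|\to0$.

Finally, we detect the obstruction through the connection on $\Lambda^+$, in the spirit of \cite{Biquard2}. Rescale $g_k$ by $\ep_k^{-2}$, and let $\Sigma\subset M_k$ be the sphere corresponding to the exceptional sphere. The curvature of $\Lambda^+|_\Sigma$ is $O(\ep_k^2)$. In radial gauges on two overlapping hemispheres, the connection forms are $O(\ep_k^2)$, so the transition function is within $O(\ep_k^2)$ of a constant in $C^1$. Patching these gauges gives an orthonormal frame $\omega_1,\omega_2,\omega_3$ of $\Lambda^+|_\Sigma$ with connection forms $O(\ep_k^2)$. By Stokes' theorem, the curvature forms $F_i$ in this frame satisfy $\int_\Sigma F_i=O(\ep_k^4)$.

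On the other hand, the metric is Einstein. So, up to a universal nonzero factor,
\begin{align*}
F_i=\Big(\cW^++\frac{\mathrm{scal}}{12}\Big)\omega_i=-\ep_k^2\big(\omega_i+o(1)\big).
\end{align*}
Hence $\int_\Sigma\omega_i\to0$ for $i=1,2,3$. A subsequence of the frames converges to a parallel frame along the exceptional sphere of the Eguchi--Hanson metric. The K\"ahler form is a constant linear combination of this frame, and its integral over the sphere is positive. This is a contradiction.
\end{proof}

\begin{thebibliography}{Ozu26}

\bibitem[Ago06]{Agol} I. Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290.

\bibitem[ALR01]{ALR} I. Agol, D. D. Long and A. W. Reid, \emph{The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. \textbf{153} (2001), 599--621.

\bibitem[And06]{AndersonDehn} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006), 219--261.

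\bibitem[And08]{Anderson} M. T. Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, arXiv:0810.4830.

\bibitem[Bam12]{Bamler} R. H. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. \textbf{14} (2012), 887--909.

\bibitem[Biq13]{Biquard} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013), 197--252.

\bibitem[Biq16]{Biquard2} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. II}, Invent. Math. \textbf{204} (2016), 473--504.

\bibitem[BR15]{BiquardRollin} O. Biquard and Y. Rollin, \emph{Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians}, Adv. Math. \textbf{285} (2015), 980--1024.

\bibitem[BK17]{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017), 1366--1401.

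\bibitem[CC96]{CC1} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem[CC97]{CC2} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CN15]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015), 1093--1165.

\bibitem[FP20]{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020), 991--1038.

\bibitem[Gia83]{Giaquinta} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Ann. of Math. Studies 105, Princeton University Press, 1983.

\bibitem[HJ22]{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, preprint, 2022.

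\bibitem[J\"ac25]{Jackel} F. J\"ackel, \emph{Effective stability of negatively curved Einstein metrics in dimensions at most 12}, preprint, 2025.

\bibitem[Koi78]{Koiso} N. Koiso, \emph{Nondeformability of Einstein metrics}, Osaka J. Math. \textbf{15} (1978), 419--433.

\bibitem[LO26]{LeBrunOzuch} C. LeBrun and T. Ozuch, \emph{Desingularizations of conformally K\"ahler, Einstein orbifolds}, arXiv:2601.19215.

\bibitem[LS94]{LeBrunSinger} C. LeBrun and M. Singer, \emph{A Kummer-type construction of self-dual 4-manifolds}, Math. Ann. \textbf{300} (1994), 165--180.

\bibitem[LS26]{LiSun} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[MV20]{MV} P. Morteza and J. A. Viaclovsky, \emph{The Calabi metric and desingularization of Einstein orbifolds}, J. Eur. Math. Soc. \textbf{22} (2020), 1201--1245.

\bibitem[Ozu20]{OzuchHigher} T. Ozuch, \emph{Higher order obstructions to the desingularization of Einstein metrics}, arXiv:2012.13316.

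\bibitem[Ozu21]{OzuchInt} T. Ozuch, \emph{Integrability of Einstein deformations and desingularizations}, arXiv:2105.13193.

\bibitem[Ozu22]{Ozuch} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds, I and II}, Geom. Topol. \textbf{26} (2022).

\bibitem[Ozu26]{OzuchToric} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Pag81]{Page} D. N. Page, \emph{A periodic but nonstationary gravitational instanton}, Phys. Lett. B \textbf{100} (1981), 313--315.

\bibitem[Sco78]{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565.

\bibitem[Spo14]{Spotti} C. Spotti, \emph{Deformations of nodal K\"ahler--Einstein del Pezzo surfaces with discrete automorphism groups}, J. London Math. Soc. \textbf{89} (2014), 539--558.

\bibitem[Yao26]{Yao} Y. Yao, \emph{Resolution of compact Einstein orbifolds in general dimensions}, arXiv:2603.14929.

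\end{thebibliography}
\end{document}
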